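\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\begin{abstract}
We study the ferromagnetic Ising model on $\bbZ^d$, $d\ge2$, in a deterministic external field with $|h_x|\ge\e$ and completely arbitrary signs. We prove that its correlations are bounded, up to a constant, by those of the zero-field model at the inverse temperature $\beta-c\e^2$. Hence strong spatial mixing holds for all $\beta<\beta_c+c\e^2$, beyond the range $\beta<\beta_c$ given by the Ding--Song--Sun inequality. The order $\e^2$ is optimal in every dimension: we construct fields with $\e\le|h_x|\le C\e$ for which phases coexist at $\beta_c+C\e^2$. It follows that a uniform field $H$ lowers the N\'eel temperature of the Ising antiferromagnet by an amount at least of order $H^2$. We also characterize the bounded fields under which the model at $\beta_c$ satisfies block factorization of entropy uniformly in the volume.
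\end{abstract}

\title[The Ising critical point in fields of arbitrary signs]{Quadratic Shift of the Ising Critical Point\\ in Fields of Arbitrary Signs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Consider the Ising model on $\bbZ^d$, $d\ge2$, with formal Gibbs weight
\begin{equation}\label{eq:model}
\exp\Big(\beta\sum_{xy}\si_x\si_y+\sum_xh_x\si_x\Big),\qquad \si_x\in\{-1,+1\},
\end{equation}
where the first sum runs over nearest-neighbor edges, $\beta>0$, and $h:\bbZ^d\to\bbR$ is the external field. At zero field, correlations decay exponentially if $\beta$ is below a critical value $\beta_c$, they fail to be summable at $\beta_c$, and there are several Gibbs measures above $\beta_c$. A nonzero constant field removes the transition altogether, as a consequence of the Lee--Yang theorem \cite{PL74}.

Fields that take both signs are outside the scope of the Lee--Yang theorem and of the classical Griffiths and GHS inequalities. They occur in several basic problems. The antiferromagnet in a uniform field is equivalent to \eqref{eq:model} with a staggered field. In the random field model the signs are independent. In the study of Gibbs--non-Gibbs transitions \cite{EFHR02} one has to control every sign pattern at once. Such fields need not destroy the ordered phase: see \cite{Dob68,JL26} for weak staggered fields, and \cite{DLX22} for weak random fields in $d\ge3$. Uniqueness in strong fields is classical \cite{Dob68,DKS85,CJN18}.

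The main general result for weak fields is the inequality of Ding, Song and Sun \cite{DSS23}, which says that the influence of a boundary condition is largest at zero field. Extensions to other single-spin distributions were obtained recently in \cite{ABBD26,Ho26}. The inequality gives exponential decay in every field when $\beta<\beta_c$. It does not distinguish a nonzero field from no field, and so it leaves open whether a weak field of arbitrary signs moves the critical point at all. For the antiferromagnet, the N\'eel temperature has long been expected to decrease quadratically in the field \cite{Fis60,RD71}. To our knowledge, it was not known that it decreases. One difficulty is that the influence in the field $\lambda h$ is not monotone in $\lambda\ge0$ on general graphs \cite{DSS23}, so one cannot simply differentiate in the strength of the field.

Our first result answers this question. We show that any field with $|h_x|\ge\e$ costs at least $c\e^2$ in inverse temperature, whatever its signs. It is enough that $|h_x|\ge\e$ on a relatively dense set of sites, and at $\beta_c$ this weaker condition turns out to be necessary and sufficient for strong spatial mixing. For the antiferromagnet we obtain the expected parabola as a bound on the coexistence region.

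Our second result shows that nothing better than $\e^2$ is true. For every small $\e$ there is a field of size $\e$ at all sites under which the model is at least as ordered as the zero-field model at $\beta-C\e^2$. Together, the two results determine the shift of the worst-case critical point up to a constant factor. The field that we construct is not the staggered one, and a matching quadratic bound for the antiferromagnet itself remains open.

Both proofs decompose a Gibbs measure, one small step at a time, into a mixture of simpler ones. The upper bound starts from the induction of \cite{DSS23}. We quantify the slack in each of its steps, and we show that a nonzero field forces a definite amount of slack nearby. This slack is traded for a decrease of the couplings, in the spirit of the enhancement arguments of \cite{AG91,BGK93,MS19}. The lower bound uses a two-point version of the mean-preserving localization of Eldan, Koehler and Zeitouni \cite{EKZ22}. The proofs of the two theorems use only standard properties of the Ising and random-cluster models.

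\section{Setting and main results}

\subsection{Ising model in a field}
We write $|x|$ for the $\ell^1$ norm and $\La_n=[-n,n]^d\cap\bbZ^d$. For a finite $\La\subset\bbZ^d$ and $\tau\in\{\pm1\}^{\bbZ^d}$, let $\mu^\tau_{\La,\beta,h}$ be the probability measure given by \eqref{eq:model} on the configurations that agree with $\tau$ outside $\La$. The constant boundary conditions are denoted by $\pm$. Expectations at zero field with plus boundary condition are written $\langle\cdot\rangle^+_{\La,\beta}$, their infinite-volume limit is $\langle\cdot\rangle^+_\beta$, and $m^*(\beta)=\langle\si_0\rangle^+_\beta$. We use the FKG and Griffiths inequalities freely; see \cite{FV17}.

Recall that $m^*(\beta)>0$ for $\beta>\beta_c$. For $\beta<\beta_c$, the quantities $\langle\si_0\si_x\rangle_\beta^+$ and $\langle\si_0\rangle^+_{\La_n,\beta}$ decay exponentially in $|x|$ and $n$, respectively \cite{ABF87,DT16}. At the critical point $m^*(\beta_c)=0$ (see \cite{ADS15} and the references there), and $\sum_x\langle\si_0\si_x\rangle^+_{\beta_c}=\infty$ \cite{Sim80}.

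\begin{definition}
For $\e>0$ and an integer $R\ge0$, let $\cH(\e,R)$ be the set of fields $h:\bbZ^d\to\bbR$ such that every site is within distance $R$ of a site $z$ with $|h_z|\ge\e$.
\end{definition}

Thus $\cH(\e,0)$ consists of the fields with $|h_x|\ge\e$ everywhere.

\subsection{Spatial mixing and entropy factorization}
The influence of the boundary on the origin is
\[
\theta_n(\beta,h)=\tfrac12\big[\mu^+_{\La_n,\beta,h}(\si_0)-\mu^-_{\La_n,\beta,h}(\si_0)\big].
\]
It is nonincreasing in $n$, and we call its limit $\theta(\beta,h)$. The Gibbs measure is unique if and only if this limit vanishes for all translates of $h$. For $x,y\in\La$ and $\mu=\mu^\tau_{\La,\beta,h}$, the influence of $y$ on $x$ is
\[
\Psi^\tau_{\La,\beta,h}(y,x)=\tfrac12\big[\mu(\si_x\mid\si_y=+1)-\mu(\si_x\mid\si_y=-1)\big]
=\frac{\cov_\mu(\si_x,\si_y)}{\var_\mu(\si_y)} .
\]
We say that \emph{strong spatial mixing} holds at $(\beta,h)$ if there are $C,m>0$ such that $\Psi^\tau_{\La,\beta,h}(y,x)\le Ce^{-m|x-y|}$ for all finite $\La$, all $\tau$, and all $x,y\in\La$.

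Following \cite{CP21}, we say that \emph{block factorization of entropy} holds at $(\beta,h)$ if there is a constant $C$ such that every $\mu=\mu^\tau_{\La,\beta,h}$ satisfies
\begin{equation}\label{eq:BF}
\Big(\min_{x\in\La}\sum_{A\ni x}\alpha_A\Big)\ent_\mu f\le C\sum_{A\subset\La}\alpha_A\,\mu(\ent_Af)
\end{equation}
for all weights $\alpha_A\ge0$ and all $f\ge0$. Here $\ent_\mu f=\mu(f\log f)-\mu(f)\log\mu(f)$, and $\ent_A$ is the same functional for the conditional measure given the spins outside $A$.

\subsection{Main results}
Throughout the paper we fix $d\ge2$ and $0<\beta_0<\beta_1<\infty$.

\begin{theorem}\label{th:upper}
For every $R\ge0$ there are constants $c,C>0$ and an integer $r$, depending only on $d,R,\beta_0,\beta_1$, with the following property. Let $\beta\in[\beta_0,\beta_1]$, $\e\in(0,1]$ and $h\in\cH(\e,R)$, and put $\beta'=\beta-c\e^2$. Then, for all finite $\La$, all $\tau$, and all $x,y\in\La$,
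\begin{equation}\label{eq:twopoint}
\Psi^\tau_{\La,\beta,h}(y,x)\le C\,\langle\si_x\si_y\rangle^+_{\beta'} ,
\end{equation}
and for all $n\ge r$,
\begin{equation}\label{eq:onearm}
\theta_n(\beta,h)\le C\,\langle\si_0\rangle^+_{\La_{n-r},\beta'} .
\end{equation}
In particular, if $\beta<\beta_c+c\e^2$, then the Gibbs measure is unique and strong spatial mixing holds.
\end{theorem}

The inequality of \cite{DSS23} gives \eqref{eq:twopoint} and \eqref{eq:onearm} for every field, with $\beta'=\beta$, $C=1$ and $r=0$. It covers all $\beta<\beta_c$, so in the corollaries we take $[\beta_0,\beta_1]=[\beta_c/2,2\beta_c]$ and assume $c\le\beta_c$.

We begin with the antiferromagnet, which has formal weight $\exp(-\beta\sum_{xy}\si_x\si_y+H\sum_x\si_x)$.

\begin{corollary}\label{cor:AF}
There is $c=c(d)>0$ such that the antiferromagnet on $\bbZ^d$ has a unique Gibbs measure, with exponentially decaying covariances, whenever $\beta<\beta_c+c\min\{H^2,1\}$. Hence, for $\beta_c\le\beta<\beta_c+c$, N\'eel order requires $|H|\le\sqrt{(\beta-\beta_c)/c}$.
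\end{corollary}

\begin{proof}
Flipping the spins on the odd sublattice gives \eqref{eq:model} with $h_x=(-1)^{|x|}H$. For $H\ne0$, apply Theorem \ref{th:upper} with $R=0$ and $\e=\min\{|H|,1\}$.
\end{proof}

Next, we identify the fields that destroy criticality.

\begin{corollary}\label{cor:iff}
Let $h$ be a bounded field. The following are equivalent:
\begin{enumerate}
\item[(a)] $h\in\cH(\e,R)$ for some $\e>0$ and $R\ge0$;
\item[(b)] strong spatial mixing holds at $(\beta_c,h)$;
\item[(c)] block factorization of entropy holds at $(\beta_c,h)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{th:upper} shows that (a) implies (b).

It is proved in \cite{BCCPSV22} that an Ising measure satisfies \eqref{eq:BF} with a constant depending only on three quantities: the maximum degree, a lower bound on the conditional single-site probabilities, and an upper bound on the largest eigenvalue of the influence matrix under all pinnings. The first two are controlled because $h$ is bounded. A pinning of $\mu^\tau_{\La,\beta_c,h}$ is a measure of the same form, so under (b) all influence matrices have uniformly bounded absolute row sums. This gives (c).

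Assume (c). Taking single-site blocks in \eqref{eq:BF} and expanding around $f=1$ gives $\var_\mu f\le C\sum_x\mu(\var_xf)$. Hence $\var_\mu(\sum_{x\in A}\si_x)\le C|A|$ for all $A\subset\La$. If (a) fails, then for every $k$ there is a ball of radius $k$ on which $|h|<1/k$. Letting $k\to\infty$, the variance bound holds for $\langle\cdot\rangle^+_{\La_n,\beta_c}$ for every $n$, and hence for $\langle\cdot\rangle^+_{\beta_c}$. This is impossible, since $m^*(\beta_c)=0$ and the critical two-point function is not summable.
\end{proof}

Our last application needs the uniformity over all sign patterns. Start from a zero-field Gibbs measure and flip each spin independently at rate $1$. Van Enter, Fern\'andez, den Hollander and Redig \cite{EFHR02} showed that the law at time $t$ is Gibbs for small $t$, and that at sufficiently low temperature it is not Gibbs for large $t$. Here \emph{Gibbs} means that the single-site conditional probabilities have a positive continuous version.

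\begin{corollary}\label{cor:Gibbs}
There is $c=c(d)>0$ such that, for $\beta>\beta_c$, the law at time $t$ is Gibbs whenever
$0<t<\frac14\log\big(c/(\beta-\beta_c)\big)$.
\end{corollary}

\begin{proof}
Let $\si$ and $\eta$ be the configurations at times $0$ and $t$, and let $\La\supset\La_n$ be finite. Given $\eta_{\La\setminus\{0\}}$, and given that $\si=\tau$ outside $\La_n$, the law of $\si$ is $\mu^\tau_{\La_n,\beta,h}$ with $h_x=\artanh(e^{-2t})\,\eta_x\ind_{x\ne0}$. This field belongs to $\cH(e^{-2t},1)$. Therefore
\[
\bbE[\eta_0\mid\eta_{\La\setminus\{0\}}]=e^{-2t}\,\bbE[\si_0\mid\eta_{\La\setminus\{0\}}]
\]
lies in an interval of length at most $2\theta_n(\beta,h)$ that is determined by $\eta_{\La_n\setminus\{0\}}$. Since $\beta-ce^{-4t}<\beta_c$, \eqref{eq:onearm} shows that this length tends to zero uniformly in $\eta$. The conditional expectations thus converge uniformly as $\La\uparrow\bbZ^d$, to a continuous function bounded by $e^{-2t}<1$ in absolute value. The same argument applies at every site.
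\end{proof}

\subsection{Optimality of the quadratic shift}
Theorem \ref{th:upper} gives $\theta(\beta,h)\le Cm^*(\beta-c\e^2)$ for all $h\in\cH(\e,0)$. The next result is a converse.

\begin{theorem}\label{th:lower}
There are $\e_0,C>0$, depending only on $d,\beta_0,\beta_1$, such that for all $\beta\in[\beta_0,\beta_1]$ and $\e\in(0,\e_0]$ there is a field $h$ with $\e\le|h_x|\le C\e$ for all $x\in\bbZ^d$ and
\[
\theta(\beta,h)\ge m^*(\beta-C\e^2).
\]
\end{theorem}

Let $\beta_*(\e)$ be the infimum of the values of $\beta$ at which some field in $\cH(\e,0)$ has more than one Gibbs measure. The two theorems immediately give the following.

\begin{corollary}\label{cor:shift}
For every $d\ge2$ there are $c,C>0$ such that, for all sufficiently small $\e$,
\[
\beta_c+c\e^2\le\beta_*(\e)\le\beta_c+C\e^2 .
\]
\end{corollary}

\section{Proof of Theorem \ref{th:upper}}
We first compare the model in a field with a zero-field model in which only the edges at a sparse set of vertices are weakened. We then spread this weakening over all edges. Both steps use the same local estimates, with which we begin.

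\subsection{Local estimates at zero field}\label{sec:local}
Let $B=B(z,L)=\{x:|x-z|\le L\}$ be a ball, $S=\{x:|x-z|=L\}$ its sphere, $B^\circ=B\setminus S$ its interior, and $E(B)$ the set of edges with both endpoints in $B$. No two vertices of $S$ are adjacent, so $E(B)$ is exactly the set of edges with an endpoint in $B^\circ$.

\begin{lemma}\label{lem:paths}
For distinct $a,w\in S$ there are paths $a=a_L,\dots,a_1$ and $w=w_L,\dots,w_1$ such that $|a_i-z|=|w_i-z|=i$ and $a_i\ne w_i$ for all $i$.
\end{lemma}

\begin{proof}
Take $z=0$, and suppose that $a_i\ne w_i$ have been chosen for some $i\ge2$. If one of them has two nonzero coordinates, then it has two neighbors of norm $i-1$, and we can choose $a_{i-1}\ne w_{i-1}$. Otherwise $a_i=iu$ and $w_i=iu'$ for distinct unit vectors $u,u'$, and we take $(i-1)u$ and $(i-1)u'$.
\end{proof}

In the rest of this subsection we consider the zero-field Ising model on a finite set $V\supset B$, with nearest-neighbor couplings $J_e\in[0,\beta_1]$, conditioned to be $+1$ on a set $W\subset V$. We assume that $J_e\ge\beta_0/2$ for $e\in E(B)$. Fix $o\in V\setminus B^\circ$ and let $M$ be the mean of $\si_o$. Constants here depend only on $d,L,\beta_0,\beta_1$.

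Let $\nu$ be the same model with the edges of $E(B)$ deleted, and define
\begin{equation}\label{eq:D}
D=\nu(\si_o\mid\si\text{ is constant on }S)-\nu(\si_o).
\end{equation}
By the Griffiths inequalities, $D\ge0$. The first estimate says that a single pair of vertices accounts for a fixed fraction of $D$. Its proof uses duplicate variables, as in \cite{Leb74}.

\begin{lemma}\label{lem:pair}
There are distinct $w,w'\in S$ such that
\[
\nu(\si_o\mid\si_w=\si_{w'})-\nu(\si_o)\ge cD.
\]
If $a\in S\cap W$, then one can take $w'=a$.
\end{lemma}

\begin{proof}
Let $n=|S|$. The indicator that $\si$ is constant on $S$ equals $2^{1-n}\sum_A\si_A$, where $A$ runs over the even subsets of $S$ and $\si_A=\prod_{x\in A}\si_x$. Its mean is at least $2^{1-n}$, so $D\le\sum_A\cov_\nu(\si_o,\si_A)$.

Let $\si,\si'$ be independent samples from $\nu$, and put $\xi=(\si+\si')/2$ and $\chi=(\si-\si')/2$. Expanding $\si_A-\si'_A$ gives
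\begin{equation}\label{eq:dup}
\cov_\nu(\si_o,\si_A)=2\sum_{A_1\subset A,\ |A_1|\text{ odd}}\bbE\big[\chi_o\,\chi_{A_1}\,\xi_{A\setminus A_1}\big].
\end{equation}
Condition on $T=\{x:\chi_x\ne0\}$. Then $\chi$ is a zero-field Ising ferromagnet on $T$, and $\xi$ is an independent Ising ferromagnet on $V\setminus T$ that equals $+1$ on $W$. For sets $A_1,A_2$ of odd size,
\[
0\le\bbE[\chi_o\chi_{A_1}\mid T]\le\sum_{w\in A_1}\bbE[\chi_o\chi_w\mid T],\qquad
0\le\bbE[\xi_{A_2}\mid T]\le\sum_{w'\in A_2}\bbE[\xi_{w'}\mid T].
\]
Indeed, in the random-cluster representation the first expectation is the probability of an event on which $o$ is connected to $A_1$. The second is the probability of an event on which $A_2$ is connected to $W$.

Set $\Gamma(w,w')=\bbE[\chi_o\chi_w\xi_{w'}]\ge0$. We have shown that
$D\le2\cdot3^nn^2\max_{w\ne w'}\Gamma(w,w')$. On the other hand, by \eqref{eq:dup},
\[
\nu(\si_o\mid\si_w=\si_{w'})-\nu(\si_o)=\frac{\cov_\nu(\si_o,\si_w\si_{w'})}{2\,\nu(\si_w=\si_{w'})}\ge\Gamma(w,w').
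\]
This proves the first claim. If $a\in S\cap W$, then $\xi_a=1$ and $\chi_a=0$. Hence $\Gamma(a,\cdot)=0$ and $\Gamma(w,w')\le\Gamma(w,a)$, so the maximum is attained with $w'=a$.
\end{proof}

Let $\phi$ be the random-cluster measure of our model, with $W$ wired, so that $M=\phi(o\leftrightarrow W)$; see \cite{Gri06}. We regard a configuration $\omega$ as the set of its open edges. For $e\in E(B)$ and $\eta\subset E(B)$, define
\[
\cI_e=\phi(o\leftrightarrow W\mid e\in\omega)-\phi(o\leftrightarrow W\mid e\notin\omega),\qquad
F(\eta)=\phi(o\leftrightarrow W\mid\omega\cap E(B)=\eta).
\]
Thus $F(\eta)$ is the mean of $\si_o$ after the edges of $\eta$ are contracted and the other edges of $E(B)$ are deleted. It is an increasing function of $\eta$.

\begin{lemma}\label{lem:inf}
Let $e\in E(B)$.
\begin{enumerate}
\item[(a)] $c\,\cI_e\le\partial M/\partial J_e\le C\,\cI_e$.
\item[(b)] $\cI_e\ge c\,[F(\eta)-F(\eta\setminus e)]$ whenever $e\in\eta\subset E(B)$.
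\item[(c)] If $W\cap B^\circ=\emptyset$, then $\cI_e\le D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given all other edges, an edge of $E(B)$ is open with probability bounded away from $0$ and $1$. Hence (a) follows from the identity
\[
\frac{\partial M}{\partial J_e}=\frac{2}{1-e^{-2J_e}}\,\phi(e\in\omega)\,\phi(e\notin\omega)\,\cI_e .
\]
Write $\omega_B=\omega\cap E(B)$. By the FKG inequality, the mean of $F(\omega_B\cup e)$ given $e\in\omega$ is at least its mean given $e\notin\omega$. Therefore
\[
\cI_e\ge\phi\big(F(\omega_B\cup e)-F(\omega_B)\mid e\notin\omega\big).
\]
The integrand is nonnegative and the event $\omega_B=\eta\setminus e$ has conditional probability at least $c$, which gives (b). Finally, $\cI_e\le F(E(B))-F(\emptyset)$, and this difference equals $D$ when $W\cap B^\circ=\emptyset$.
\end{proof}

\subsection{Localization step}
Fix a finite $V\subset\bbZ^d$ and $\beta\in[\beta_0,\beta_1]$. A \emph{state} is a triple $X=(W,E,g)$, where $W\subset V$, $E$ is a set of nearest-neighbor edges of $V$, and $g\in\bbR^V$. Its \emph{size} is the number of edges of $E$ that are not contained in $W$. Let $\mu_X^\pm$ be the Ising measure on $(V,E)$ with coupling $\beta$ and field $g$, conditioned to be $\pm1$ on $W$, and put
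\[
\Delta_X(o)=\tfrac12\big[\mu_X^+(\si_o)-\mu_X^-(\si_o)\big].
\]

A vertex $v\notin W$ is a \emph{frontier vertex} if the set $E(v,W)$ of edges of $E$ joining it to $W$ is nonempty. For such a vertex let $t=\beta|E(v,W)|$, and define $k=k(X,v)$ and $s$ by
\begin{equation}\label{eq:ks}
\mu_X^\pm(\si_v)=\tanh\big(k\pm(s+t)\big).
\end{equation}
We call $k$ the \emph{asymmetry} at $v$. If the edges $E(v,W)$ are deleted, the two means become $\tanh(k\pm s)$, so $s\ge0$ by FKG. A change of $g_v$ shifts $k$ and leaves $s$ unchanged. Both numbers $k\pm(s+t)$ are within $2d\beta$ of $g_v$, so $s+t\le2d\beta$. Define
\[
\pi(u)=\frac{1+e^{2u}}{1+e^{2(u+t)}},\qquad u\ge0 .
\]
This function decreases from $1-\tanh t$ to $e^{-2t}$.

Let $X^v=(W\cup\{v\},E,g)$. The next lemma is an exact and quantitative form of the decomposition in \cite[Section 2]{DSS23}.

\begin{lemma}\label{lem:step}
There are $p\in(0,1)$ and a state $X_v=(W,E\setminus E(v,W),g')$, with $g'=g$ off $v$, such that for both signs
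\begin{equation}\label{eq:mix}
\mu_X^\pm=p\,\mu^\pm_{X_v}+(1-p)\,\mu^\pm_{X^v},
\end{equation}
and
\begin{equation}\label{eq:gain}
p-\pi(s)\ge\tanh(\beta)\,\frac{k^2}{k^2+e^{8d\beta}} .
\end{equation}
\end{lemma}

\begin{proof}
Put $K=e^{2(s+t)}$, and let $k'=k+g'_v-g_v$, which we are free to choose. The measures $\mu^\pm_X$ and $\mu^\pm_{X_v}$ have the same conditional laws given $\si_v$, and $\mu^\pm_{X^v}$ is the conditional law given $\si_v=\pm1$. So it suffices to check \eqref{eq:mix} on the event $\si_v=\mp1$, where it reads
\[
p\,(1+Ke^{\pm2k})-1=e^{2s\pm2k'} .
\]
These two equations have a solution $k'$ if their left sides are positive and have product $e^{4s}$. As $p$ increases from $(1+Ke^{-2|k|})^{-1}$ to $1$, the product increases from $0$ to $K^2>e^{4s}$. Hence a suitable $p$ exists.

Expanding the product gives
\[
\big(p(1+K)-1\big)^2-e^{4s}=4p(1-p)K\sinh^2k .
\]
Since $p(1+K)-1>0$, we get $p(1+K)-1\ge e^{2s}$, that is, $p\ge\pi(s)$. The left side of the last display equals
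\[
(p-\pi(s))(1+K)\big(p(1+K)-1+e^{2s}\big)\le4K^2(p-\pi(s)).
\]
Moreover $p\ge e^{-2t}\ge1/K$ and $1-p\ge\tanh t-(p-\pi(s))$. It follows that
\[
K^2(p-\pi(s))\ge\big(\tanh t-(p-\pi(s))\big)k^2 .
\]
This implies \eqref{eq:gain}, because $t\ge\beta$ and $K\le e^{4d\beta}$.
\end{proof}

\subsection{Comparison with a weakened model}
In this subsection constants depend only on $d,\beta_0,\beta_1$. Fix $\e\in(0,1]$ and set $\delta=c_0\e^2$, where $c_0\le\beta_0/2$ will be chosen below. For a state $X=(W,E,g)$ and a set $Z\subset V$, consider the zero-field model on $(V,E)$, conditioned to be $+1$ on $W$, with coupling $\beta-\delta$ on the edges incident to $Z$ and $\beta$ on the others. Let $M_{X,Z}(o)$ be the mean of $\si_o$ in this model.

Write $B_z=B(z,3)$. We call the pair $(X,Z)$ \emph{admissible} if the balls $B_z$, $z\in Z$, are disjoint subsets of $V$, and each $z\in Z$ satisfies
\[
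|g_z|\ge\e,\qquad E(B_z)\subset E,\qquad W\cap B_z^\circ=\emptyset,\qquad|W\cap B_z|\le1 .
\]

\begin{lemma}\label{lem:main}
If $c_0$ is small enough, then $\Delta_X(o)\le M_{X,Z}(o)$ for every admissible pair $(X,Z)$ and every $o\in V\setminus\bigcup_{z\in Z}B_z^\circ$.
\end{lemma}

\begin{proof}
We use induction on the size of $X$, for all $Z$ and $o$ simultaneously. If there is no frontier vertex, both sides equal $\ind_{o\in W}$. This includes size zero. Now let $N\ge1$, and assume the lemma for all sizes less than $N$. Write
\[
G(X,Z)=M_{X,Z}(o)-\Delta_X(o).
\]

\smallskip\noindent\emph{Step 1: two consequences of the induction hypothesis.}
Let $(X,Z)$ be any admissible pair of size at most $N$, and let $o$ be as in the statement. Call a frontier vertex $v$ \emph{allowed} if $(X^v,Z)$ is admissible. We claim that, for such a vertex,
\begin{align}
G(X,Z)&\ge\tanh(\beta)\,G(X^v,Z)\ge0,\label{eq:propagate}\\
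G(X,Z)&\ge c\,\min\{k(X,v)^2,1\}\,\big[M_{X^v,Z}(o)-M_{X_v,Z}(o)\big].\label{eq:collect}
\end{align}

Neither $v$ nor any vertex of $W$ lies in an interior $B_z^\circ$. Hence the edges $E(v,W)$ belong to none of the balls, and deleting them and changing $g_v$ preserves admissibility. Both $X_v$ and $X^v$ are smaller than $X$, so $G(X_v,Z)\ge0$ and $G(X^v,Z)\ge0$.

Write $M_{X_v,Z}(v)=\tanh\zeta$. Delete $E(v,W)$, replace $g_v$ by $g_v-k$, and apply the induction hypothesis at the vertex $v$. This gives $\tanh s\le\tanh\zeta$. Therefore $q:=\pi(\zeta)$ satisfies $q\le\pi(s)\le p$ and $1-q\ge\tanh\beta$. In the zero-field model, restoring the edges $E(v,W)$ multiplies the probability of $\si_v=-1$ by $q$. Thus
\[
M_{X,Z}(o)=q\,M_{X_v,Z}(o)+(1-q)\,M_{X^v,Z}(o).
\]
Combining this with \eqref{eq:mix}, we can write $G(X,Z)$ in two ways:
\begin{align*}
G(X,Z)&=q\,G(X_v,Z)+(1-q)\,G(X^v,Z)+(p-q)\big[\Delta_{X^v}(o)-\Delta_{X_v}(o)\big]\\
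&=p\,G(X_v,Z)+(1-p)\,G(X^v,Z)+(p-q)\big[M_{X^v,Z}(o)-M_{X_v,Z}(o)\big].
\end{align*}
Both brackets are nonnegative by FKG. The first line gives \eqref{eq:propagate}. The second line and \eqref{eq:gain} give \eqref{eq:collect}.

Now let $(X,Z)$ have size $N$. If no ball $B_z$ meets $W$, then every frontier vertex is allowed, and \eqref{eq:propagate} completes the induction step. So suppose that $W\cap B_z=\{a\}$ for some $z\in Z$. After a translation, $z=0$. Put $B=B_0$ and $Z'=Z\setminus\{0\}$. Define $\nu$ and $D$ as in \eqref{eq:D}, for the model that gives $M_{X,Z}(o)$. They do not depend on the couplings in $E(B)$. Raising the $2d$ couplings at the origin from $\beta-\delta$ to $\beta$, and using parts (a) and (c) of Lemma \ref{lem:inf}, we obtain
\begin{equation}\label{eq:cost}
G(X,Z)\ge G(X,Z')-C\delta D .
\end{equation}
We will show that
\begin{equation}\label{eq:profit}
G(X,Z')\ge c\,\e^2D .
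\end{equation}
The constants in these two bounds do not depend on $c_0$ or $N$. For small $c_0$ they give $G(X,Z)\ge0$, as required.

\smallskip\noindent\emph{Step 2: surrounding the origin.}
By Lemma \ref{lem:pair}, there is a vertex $w\ne a$ on the sphere of $B$ such that
\begin{equation}\label{eq:exit}
\nu(\si_o\mid\si_w=+1)-\nu(\si_o)\ge cD .
\end{equation}
Take the paths $a,a_2,a_1$ and $w,w_2,w_1$ from Lemma \ref{lem:paths}, and set
\[
A=B^\circ\setminus\{0,\,w_1,\,w_2,\,2w_1\}.
\]
This set contains every neighbor of $0$ except $w_1$. It also contains a neighbor of $w_1$, because at least one of the $2d-2$ vertices $w_1+u$, with $u$ a unit vector orthogonal to $w_1$, differs from $w_2$.

The set $A\cup\{a\}$ is connected. Indeed, two orthogonal unit vectors $u,u'\in A$ are joined through $u+u'$, which lies in $A$ because it is not adjacent to $w_1$. Two opposite unit vectors in $A$ are both orthogonal to a third one in $A$. Every vertex of norm $2$ other than $2w_1$ is adjacent to a unit vector in $A$. Finally $a_2\in A$, since $a_2\ne w_2$ and $a_2$ is adjacent to $a_1\ne w_1$.

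We can therefore add the vertices of $A$ to $W$ one at a time, each being a frontier vertex when it is added. They lie in no other ball, so they are allowed for $Z'$. Call the resulting state $Y$. Its edge set and field are those of $X$, and both $0$ and $w_1$ are allowed frontier vertices of $(Y,Z')$. By \eqref{eq:propagate},
\begin{equation}\label{eq:reach}
G(X,Z')\ge c\,\max\big\{G(Y,Z'),\,G(Y^0,Z')\big\}.
\end{equation}

\smallskip\noindent\emph{Step 3: the field forces an asymmetry.}
For a state $U$ with frontier vertex $v$, let $k$ and $K=e^{2(s+t)}$ be given by \eqref{eq:ks}, and define
\[
\ell(U,v)=\log\frac{\mu_U^+(\si_v=+1)}{\mu_U^-(\si_v=-1)}=\log\frac{K+e^{2k}}{K+e^{-2k}} .
\]
Since $K\ge1$, we have $|\ell(U,v)|\le2|k|$. Computing the ratio of $\mu_Y^+(\si_0=\si_{w_1}=+1)$ to $\mu_Y^-(\si_0=\si_{w_1}=-1)$ in the two possible orders gives
\[
\ell(Y,0)+\ell(Y^0,w_1)=\ell(Y,w_1)+\ell(Y^{w_1},0).
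\]
In the state $Y^{w_1}$ all neighbors of the origin are fixed. For the last term we thus have $k=g_0$ and $K=e^{4d\beta}$, and so $|\ell(Y^{w_1},0)|\ge c\e$. Consequently, at least one of the three pairs
\[
(U,v)\in\big\{(Y,0),\ (Y,w_1),\ (Y^0,w_1)\big\}
\]
satisfies $|k(U,v)|\ge c\e$. Fix such a pair.

\smallskip\noindent\emph{Step 4: the asymmetry is felt at $o$.}
Apply Lemma \ref{lem:inf}(b) to the model that gives $M_{U,Z'}(o)$. Let $e\in E(B)$ be an edge from $v$ to a fixed vertex of $U$. Let $\eta$ consist of $e$ and the part of the path $0,w_1,w_2,w$ that goes from $v$ to $w$. This part contains no fixed vertex, and it meets the sphere only at $w$. Therefore
\[
F(\eta)=\nu(\si_o\mid\si_w=+1),\qquad F(\eta\setminus e)=\nu(\si_o).
\]
Conditioning $e$ to be open gives the mean $M_{U^v,Z'}(o)$. Conditioning it to be closed gives a mean at least $M_{U_v,Z'}(o)$. By \eqref{eq:exit},
\[
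M_{U^v,Z'}(o)-M_{U_v,Z'}(o)\ge\cI_e\ge cD .
\]
Now \eqref{eq:collect} gives $G(U,Z')\ge c\e^2D$. Together with \eqref{eq:reach}, this proves \eqref{eq:profit}.
\end{proof}

\subsection{Spreading the weakening}
From now on constants may also depend on $R$. Put $L=R+7$.

\begin{lemma}\label{lem:spread}
There is $c>0$ such that the following holds with $\beta'=\beta-c\e^2\ge\beta_0/2$. Let $g\in\cH(\e,R)$, let $V\subset\bbZ^d$ be finite, and let $X=(W,E,g|_V)$, where $E$ is the set of all edges of $V$. For every $o\in V$,
\[
\Delta_X(o)\le\phi_{J}(o\leftrightarrow W),
\]
where $\phi_J$ is the random-cluster measure on $V$ with $W$ wired, for some couplings $J_e\in\{\beta',\beta\}$ that equal $\beta'$ on all edges at distance more than $2L$ from $W\cup\{o\}\cup V^c$.
\end{lemma}

\begin{proof}
Choose a maximal subset $Z_0$ of $\{z:|g_z|\ge\e\}$ with mutual distances at least $7$. Every site is within distance $R+6=L-1$ of $Z_0$. Let $Z$ be the set of $z\in Z_0$ such that $B(z,L)\subset V\setminus(W\cup\{o\})$. Then $(X,Z)$ is admissible, and Lemma \ref{lem:main} gives $\Delta_X(o)\le M_{X,Z}(o)$.

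Let $E_0$ be the set of edges incident to $Z$, and let $E_1=\bigcup_{z\in Z}E(B(z,L))$. The set $E_1$ contains every edge at distance more than $2L$ from $W\cup\{o\}\cup V^c$. For couplings $J_e\in[\beta_0/2,\beta_1]$, write $M(J)=\phi_J(o\leftrightarrow W)$.

Fix $z\in Z$ and apply Section \ref{sec:local} to $B=B(z,L)$. Take $w,w'$ from Lemma \ref{lem:pair}. By Lemma \ref{lem:paths}, they are joined by a simple path $\eta\subset E(B)$ that passes through $z$ and has all its inner vertices in $B^\circ$. If $f$ is an edge of $\eta$ at $z$, then
\[
F(\eta)-F(\eta\setminus f)=\nu(\si_o\mid\si_w=\si_{w'})-\nu(\si_o)\ge cD .
\]
By Lemma \ref{lem:inf}, $\partial M/\partial J_e\le CD\le C'\,\partial M/\partial J_f$ for all $e\in E(B)$. Summing over $e$ and $z$, we find a constant $C_1\ge1$ such that
\[
\sum_{e\in E_1}\frac{\partial M}{\partial J_e}\le C_1\sum_{f\in E_0}\frac{\partial M}{\partial J_f}.
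\]
Hence $M$ is nondecreasing along the segment
\[
J^u_e=\beta-(1-u)\,\delta\,\ind_{e\in E_0}-u\,(\delta/C_1)\,\ind_{e\in E_1},\qquad u\in[0,1].
\]
Since $M(J^0)=M_{X,Z}(o)$, the lemma holds with $J=J^1$ and $c=c_0/C_1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:upper}}
Let $r=2L+1$. Changing a bounded number of couplings from $\beta$ to $\beta'$ changes every random-cluster probability by at most a constant factor.

To prove \eqref{eq:onearm}, apply Lemma \ref{lem:spread} with $g=h$, $V=\La_{n+1}$, $W=\La_{n+1}\setminus\La_n$ and $o=0$. Then $\Delta_X(o)=\theta_n(\beta,h)$. Set the couplings within distance $2L$ of the origin to $\beta'$, at the cost of a constant factor. All edges that meet $\La_{n-r}$ now have coupling $\beta'$. Fixing the spins outside $\La_{n-r}$ to $+1$ can only increase the mean of $\si_0$, and \eqref{eq:onearm} follows.

To prove \eqref{eq:twopoint}, let $g=h$ on $\La$ and $g=\lambda\tau$ outside $\La$, where $\lambda\ge1$. Then $g\in\cH(\e,R)$. Apply Lemma \ref{lem:spread} with $V=\La_n$, $W=\{y\}$ and $o=x$, where $n$ is so large that $\La\subset\La_{n-r}$. Set the couplings within distance $2L$ of $x$ or $y$ to $\beta'$, and fix the spins outside $\La_{n-r}$ to $+1$. By the Griffiths inequalities,
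\[
\Delta_X(x)\le C\,\langle\si_x\si_y\rangle^+_{\La_{n-r},\beta'} .
\]
As $\lambda\to\infty$, the left side tends to $\Psi^\tau_{\La,\beta,h}(y,x)$. Letting $n\to\infty$ gives \eqref{eq:twopoint}.

The last assertion follows from the exponential decay at $\beta'<\beta_c$ and the translation invariance of $\cH(\e,R)$. \qed

\section{Proof of Theorem \ref{th:lower}}
We start at zero field with couplings $\beta-\delta$, and we raise the couplings to $\beta$ one edge at a time. Each step writes the current measure as a mixture of two Ising measures with the larger coupling and slightly different fields. Following the idea of \cite{EKZ22}, we choose the fields so that the mean of a given observable is preserved. Covariances with this observable are then preserved on average. There remains one free parameter, which we use to keep the new fields away from zero.

\subsection{Mean-preserving decomposition}
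Fix $n\ge1$, and identify all sites outside $\La_n$ to a single vertex $\partial$, which carries a spin $\si_\partial$. Let $\mu_{J,g}$ be the Ising measure on this graph with couplings $J$, field $g$ on $\La_n$, and no field at $\partial$. Constants in this section depend only on $d,\beta_0,\beta_1$.

\begin{lemma}\label{lem:split}
There are $\delta_0,c_2,C_2>0$ with the following property. Suppose that all $J_e\in[\beta_0/2,\beta_1]$, that $\|g\|_\infty\le1$, that $0<\delta\le\delta_0$, and that $\e\le c_2\sqrt\delta$. Let $J'$ be obtained from $J$ by adding $\delta$ on one edge $xy$ of $\La_n$. Then $\mu_{J,g}$ is a convex combination of two measures $\mu_{J',g^1}$ and $\mu_{J',g^2}$ such that, for $i=1,2$:
\begin{enumerate}
\item[(a)] $\mu_{J',g^i}(\si_0)=\mu_{J,g}(\si_0)$;
\item[(b)] $g^i=g$ off $\{x,y\}$, and $\|g^i-g\|_\infty\le C_2\sqrt\delta$;
\item[(c)] $|g^i_x|\ge\e$ and $|g^i_y|\ge\e$.
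\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mu=\mu_{J,g}$, $\mu'=\mu_{J',g}$ and $\vartheta=\tanh\delta$, so that $\mu\propto(1-\vartheta\si_x\si_y)\,\mu'$. For $a>0>b$, put $a'=\vartheta/b$, $b'=\vartheta/a$ and $\rho=-\vartheta/(ab)>0$. Then $(a',b')=-\rho\,(a,b)$, and
\begin{equation}\label{eq:twoterm}
\rho\,(1+a\si_x)(1+b\si_y)+(1+a'\si_x)(1+b'\si_y)=(1+\rho)(1-\vartheta\si_x\si_y).
\end{equation}
If $a,b,a',b'\in(-1,1)$, this expresses $\mu$ as a mixture of $\mu_{J',g^1}$ and $\mu_{J',g^2}$. The field $g^1$ is obtained by adding $\artanh a$ at $x$ and $\artanh b$ at $y$, and $g^2$ is obtained in the same way from $a',b'$. If (a) holds for $i=1$, then it holds for $i=2$.

The function $\mu(\si_0\mid\si_x,\si_y)$ is increasing, and it is the same for all the measures involved. Suppose first that it is not constant. Let $f$ be this function, centered under $\mu$ and scaled so that $f(+,+)-f(-,-)=1$. Then $|f|\le1$. Under $\mu$, all four values of $(\si_x,\si_y)$ have probability bounded below, and their log-odds ratio is at least $4J_{xy}$ by FKG. Hence
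\[
\mu(\si_y=+1\mid\si_x=+1)-\mu(\si_y=+1\mid\si_x=-1)\ge c .
\]
Coupling these two conditional laws monotonically gives
$\mu(f\mid\si_x=+1)-\mu(f\mid\si_x=-1)\ge c$. Thus $\mu(f\si_x)\ge2c_1$ for a constant $c_1>0$, and likewise $\mu(f\si_y)\ge2c_1$. For small $\delta$, the numbers
\[
A_x=\mu'(f\si_x),\qquad A_y=\mu'(f\si_y),\qquad A_{xy}=\mu'(f\si_x\si_y)
\]
therefore satisfy $A_x,A_y\in[c_1,1]$ and $|A_{xy}|\le1$. Since $\mu(f)=0$, we have $\mu'(f)=\vartheta A_{xy}$. Condition (a) for $i=1$ becomes $aA_x+bA_y+(ab+\vartheta)A_{xy}=0$, that is,
\begin{equation}\label{eq:b}
b=-\frac{aA_x+\vartheta A_{xy}}{A_y+aA_{xy}} .
\end{equation}
If $\mu(\si_0\mid\si_x,\si_y)$ is constant, then (a) is automatic, and we use $b=-a$ in place of \eqref{eq:b}.

Consider the five candidates $a_j=(8/c_1^2)^j\sqrt\vartheta$, $j=0,\dots,4$, and the corresponding $b_j,a'_j,b'_j$. If $\delta_0$ is small, then $-b_j/a_j\in[c_1/2,\,2/c_1]$. Hence each of the four sequences $(a_j)$, $(b_j)$, $(a'_j)$, $(b'_j)$ has constant sign and is monotone, with consecutive terms differing by a factor at least $2$. All terms have absolute value between $c\sqrt\delta$ and $C\sqrt\delta\le1/2$. This gives (b) for every candidate.

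It also shows that two terms of the same sequence differ by at least $c\sqrt\delta$, and the same is then true of their images under $\artanh$. Take $c_2=c/2$. Each of the four fields $g^1_x,g^1_y,g^2_x,g^2_y$ then lies in $(-\e,\e)$ for at most one $j$. At least one of the five candidates satisfies (c).
\end{proof}

\subsection{Proof of Theorem \ref{th:lower}}
Set $\delta=(\e/c_2)^2$. Choose $\e_0$ so that $\delta\le\min\{\delta_0,\beta_0/2\}$ and $2dC_2\sqrt\delta\le1$ for all $\e\le\e_0$. Start with $g=0$, with coupling $\beta-\delta$ on the edges of $\La_n$, and with coupling $\beta$ on the edges to $\partial$. By spin-flip symmetry and the Griffiths inequalities,
\begin{equation}\label{eq:keep}
\cov(\si_0,\si_\partial)\ge m^*(\beta-\delta).
\end{equation}

Apply Lemma \ref{lem:split} once to each edge of $\La_n$. By (a), the covariance of $\si_0$ and $\si_\partial$ before a step is a convex combination of the covariances under the two new measures. We keep the measure with the larger covariance, so \eqref{eq:keep} persists. The field at a site is changed at most $2d$ times, so its absolute value stays at most $2dC_2\sqrt\delta\le1$. By (c), its absolute value is at least $\e$ after its last change.

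At the end all couplings equal $\beta$, and the field $h^{(n)}$ satisfies $\e\le|h^{(n)}_x|\le(2dC_2/c_2)\,\e$ on $\La_n$. For this measure,
\[
\cov(\si_0,\si_\partial)=\var(\si_\partial)\,\theta_n(\beta,h^{(n)})\le\theta_n(\beta,h^{(n)}).
\]
Consequently $\theta_j(\beta,h^{(n)})\ge m^*(\beta-\delta)$ for all $j\le n$. Along a subsequence, $h^{(n)}$ converges pointwise to a field $h$ on $\bbZ^d$ with the same bounds. Each $\theta_j$ is a continuous function of finitely many values of the field, so $\theta_j(\beta,h)\ge m^*(\beta-\delta)$ for all $j$. Letting $j\to\infty$ proves the theorem, with $C=\max\{c_2^{-2},\,2dC_2/c_2\}$ and $\e_0$ decreased so that $C\e_0^2\le\beta_0$. \qed

\end{document}
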